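# The Fatou problem for quasiregular mappings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Fatou problem for quasiregular mappings in all dimensions. Every bounded $K$-quasiregular map of the unit ball of $\mathbb R^n$ has nontangential limits on a set whose Hausdorff dimension in every boundary cap is at least $\alpha(n,K)>0$. For $n\ge3$ it was not known that even one radial limit must exist. Conversely, for every $\varepsilon>0$ we construct a bounded quasiregular map whose radial limits exist only on a set of dimension at most $\varepsilon$. Thus Fatou's almost-everywhere theorem fails in every dimension. The existence theorem follows from a version of Bourgain's radial variation theorem for nonlinear equations with measurable coefficients. It does not extend to quasiregular curves.

## 1. Introduction

Let $n\geq 2$. A continuous map $f\in W^{1,n}_{\rm loc}(\Omega,\mathbb R^n)$ is *$K$-quasiregular* if $|Df|^n\le KJ_f$ almost everywhere. These maps are the $n$-dimensional counterparts of holomorphic functions. By Fatou's theorem, a bounded holomorphic function in the disk has radial limits almost everywhere. The Fatou problem asks two questions about a bounded quasiregular map of the unit ball $\mathbb B^n$, $n\ge3$.

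1. Does it have radial limits almost everywhere?
2. Does it have a radial limit at even one point?

See Martin's survey [Ma] for both questions, and [AC, §2] for their status in 2026. The problem motivated Wolff's work on the $p$-Laplacian [W]; see [V, §8]. In the plane it reduces to the holomorphic case by Stoïlow factorization, which has no analogue for $n\ge3$.

### Previous results

- Martio and Rickman [MR] obtained radial limits almost everywhere when the multiplicity of $f$ in $B(0,r)$ is $O((1-r)^{-a})$ with $a<n-1$. See also [KMV].
- Rajala [Ra] obtained radial limits at infinitely many points when $f$ is a local homeomorphism.
- Martio and Srebro [MS], Heinonen and Rickman [HR], and Pankka and Wu [PW] constructed bounded quasiregular maps without radial limits on sets of dimension arbitrarily close to $n-1$.
- Bounded $p$-harmonic functions have radial limits on a set of positive dimension [MW, FGMS], but not necessarily almost everywhere [W]. These results do not cover the coordinate functions of quasiregular maps, whose equations are nonlinear and have only measurable coefficients.

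### New results

We answer the second question affirmatively and the first negatively. Throughout, $\dim$ denotes Hausdorff dimension.

**Theorem 1.** *For $n\ge2$ and $K\ge1$ there is $\alpha=\alpha(n,K)>0$ with the following property. Let $f:\mathbb B^n\to\mathbb R^n$ be $K$-quasiregular and bounded, or more generally have its image in a half-space. Then in every nonempty open subset of $\partial\mathbb B^n$, the points where $f$ has a finite nontangential limit form a set of dimension at least $\alpha$.*

**Theorem 2.** *For $n\ge2$ and $\varepsilon>0$ there are a set $E\subset\partial\mathbb B^n$ with $\dim E\le\varepsilon$ and nonconstant bounded quasiregular maps $f,g:\mathbb B^n\to\mathbb R^n$ such that, at every point of $\partial\mathbb B^n\setminus E$, the map $f$ has no radial limit and $g$ has nontangential limit $0$.*

So the infimum of the dimension of the set of radial limits, over all bounded $K$-quasiregular maps, is positive for each $K$ and tends to $0$ as $K\to\infty$. We do not determine its exact value. The map $g$ shows that the F. and M. Riesz uniqueness theorem also fails in every dimension.

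Theorem 1 follows from a result on scalar equations. Let
$$\mathbb H=\{z=(x,t):x\in\mathbb R^{n-1},\ t>0\}.$$
Write $\rho$ for the hyperbolic distance, with length element $|dz|/t$, and $\mathsf B(z,r)$ for closed hyperbolic balls. For a continuous map $g$ on $\mathbb H$, and for $r\ge1$ and $t_0>0$, put
$$\operatorname{Var}_{r,t_0}g(\xi)=\sum_{j\ge0}\operatorname{diam}g\big(\mathsf B((\xi,e^{-j}t_0),r)\big),\qquad \xi\in\mathbb R^{n-1}.$$
If this is finite for every $r$, then $g$ has a finite nontangential limit at $\xi$. Indeed, consecutive balls overlap, and for large $r$ they cover any given truncated cone at $\xi$.

We consider continuous weak solutions of $\operatorname{div}\mathcal A(z,\nabla u)=0$ under the standard unweighted assumptions of [HKM]. Thus $1<p<\infty$, the map $\mathcal A(z,\zeta)$ is measurable in $z$, continuous and strictly monotone in $\zeta$, and
$$\mathcal A(z,\zeta)\cdot\zeta\ge\Lambda^{-1}|\zeta|^p,\qquad|\mathcal A(z,\zeta)|\le\Lambda|\zeta|^{p-1},\qquad \mathcal A(z,\lambda\zeta)=\lambda|\lambda|^{p-2}\mathcal A(z,\zeta).$$

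**Theorem 3.** *Let $u$ be a positive solution in $\mathbb H$ and let $z_0=(x_0,t_0)\in\mathbb H$. There is a Borel probability measure $\mu$ on $\{\xi:|\xi-x_0|\le Ct_0\}$ such that*
$$\mu(E)\le C\Big(\frac{\operatorname{diam}E}{t_0}\Big)^{\alpha}\quad\text{for all Borel sets }E,\qquad\int\operatorname{Var}_{r,t_0}u\,d\mu\le C_r\,u(z_0)\quad\text{for all }r\ge1 .$$
*The constants $\alpha>0$ and $C$ depend only on $n,p,\Lambda$, and $C_r$ depends also on $r$.*

For positive harmonic functions, the existence of points of finite radial variation is Bourgain's theorem [B1, B2]. It was extended to higher dimensions and to Lipschitz domains in [MH, FMR]. Those proofs are linear, and in smooth domains they give full dimension. Full dimension is false in our generality, by Proposition 10 below.

Our last result concerns Pankka's quasiregular curves [P]. Soultanis [S] showed that the multi-valued inverse of a proper quasiregular map is a quasiregular curve for the trace of the volume form, that is, the sum of the volume forms of the factors of $(\mathbb R^n)^Q$. He used this to transfer interior regularity from curves to maps. At the boundary the two theories differ, already for this form with $Q=2$.

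**Proposition 4.** *Let $\omega$ be the sum of the volume forms of the two factors of $\mathbb R^n\times\mathbb R^n$. There is a bounded, locally Lipschitz map $f:\mathbb B^n\to\mathbb R^n\times\mathbb R^n$ that satisfies $|Df|^n\le K\star f^*\omega$ almost everywhere for some $K$, and has no radial limit at any point.*

### Method

It is easy to find paths along which a bounded solution converges. The difficulty is that they may be tangential, and Lindelöf's theorem fails for $n\ge3$ [Ri]. We construct a path along which a certain potential increases linearly, although it can increase at most at a fixed rate per unit of hyperbolic distance. Such a path is a quasigeodesic, and therefore nontangential.

The argument uses only Harnack's inequality and a decay estimate for subsolutions. This pairing was suggested by De Silva and Savin's proof of the boundary Harnack principle [DS]. The random branching that gives positive dimension has a model on trees [KW].

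The maps in Theorem 2 are lacunary sums of Zorich-type maps, in the spirit of Wolff's gap series. The transition between consecutive frequencies is explicit. A related interpolation in $\mathbb R^3$ appears in [NS].

## 2. Standard facts

In Sections 2–4, constants depend only on $n,p,\Lambda$ unless indicated otherwise. The class of equations is invariant under dilations and horizontal translations. If $u$ is a solution, so is $au+b$ for real $a,b$. We use the elementary bounds
$$|\log t(z)-\log t(w)|\le\rho(z,w),\qquad |z-w|\le e^{\rho(z,w)}t(z),$$
and the following known results.

**(F1) Harnack's inequality** [HKM, Ch. 6]. If a solution $g$ is nonnegative on $\mathsf B(z,r+1)$, then $g\le H_r\,g(z)$ on $\mathsf B(z,r)$, where $H_r\geq 1$.

**(F2) Decay of subsolutions** [HKM, Ch. 3]. The positive part of a solution is a subsolution. There is $\theta\in(0,1)$ with the following property. If $w\ge0$ is a bounded continuous subsolution in the Euclidean ball $B(0,2r)$ and vanishes on its lower half, then
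$$\sup_{B(0,r)}w\le\theta\sup_{B(0,2r)}w .$$
This is the weak Harnack inequality for $\sup w-w$. Here $\mathcal A$ is extended to $t\le 0$ by $|\zeta|^{p-2}\zeta$.

**(F3) Energy and oscillation** [HKM, Ch. 3]. If $p=n$, every solution $g$ in $\mathbb H$ satisfies
$$\operatorname*{osc}_{\mathsf B(z,r)}g\le C_r\|\nabla g\|_{L^n(\mathsf B(z,r+1))}\le C_r'\operatorname*{osc}_{\mathsf B(z,r+2)}g .$$
The first inequality is the local sup estimate combined with Poincaré's inequality. The second is Caccioppoli's inequality.

**(F4) Reshetnyak's theorem** [HKM, Ch. 14]. The coordinate functions of a $K$-quasiregular map solve an equation of the above type, with $p=n$ and $\Lambda=\Lambda(n,K)$.

**(F5) The Morse lemma** [BH, III.H.1.7 and III.H.3.1]. Suppose that a sequence $(z_k)_{k\ge0}$ in $\mathbb H$ satisfies $c|k-l|\le\rho(z_k,z_l)\le R|k-l|$, where $c>0$. Then it lies within Hausdorff distance $R_1=R_1(c,R)$ of a geodesic ray starting at $z_0$.

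## 3. Proof of Theorem 3

Put $U=-u$, so that $U$ is a negative solution.

### 3.1. A growth lemma

**Lemma 5.** *There are $\beta\in(0,1]$ and $R_0>0$ such that, whenever $y\in\mathbb H$ and $m<U(y)$, some $y'\in\mathsf B(y,R_0)$ satisfies*
$$\frac{U(y')-m}{t(y')^\beta}\ge12\,\frac{U(y)-m}{t(y)^\beta}.$$

*Proof.* Choose $\beta\in(0,1]$ with $2^\beta\theta<1$, and an integer $j\ge2$ with $12\cdot2^{j\beta}\theta^{j-1}<\frac12$. Put $\delta=24^{-1/\beta}$. Normalize so that $y=(0,1)$ and $U(y)-m=1$. Choose $R_0$ so that $\mathsf B(y,R_0)$ contains
$$Q=\{z:|z|\le2^j,\ t\ge\delta/2\}.$$

If the conclusion fails, then $U-m<12t^\beta$ on $Q$. Hence $w=(U-m-\frac12)_+$ vanishes on $Q\cap\{t\le\delta\}$. Extend $w|_Q$ by zero to $t<\delta/2$. The result is a subsolution in $B(0,2^j)$, bounded by $12\cdot2^{j\beta}$. Applying (F2) $j-1$ times gives
$$\tfrac12=w(y)\le 12\cdot2^{j\beta}\theta^{j-1}<\tfrac12,$$
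a contradiction. ∎

### 3.2. States and their successors

Define $A$ by $e^A=12H_1$, and put $M=e^{2A}$. For $z\in\mathbb H$ and $m\in\mathbb R$ let
$$V(z,m)=\sup_{y\in\mathbb H}\,(U(y)-m)_+\,e^{-A\rho(z,y)}.$$
Since $U$ is continuous and bounded above, the supremum is finite and attained. The definition gives
$$V(z',m)\le e^{A\rho(z,z')}V(z,m),\tag{1}$$
$$V(z,m)-(m'-m)\le V(z,m')\le V(z,m)\qquad(m'\ge m).\tag{2}$$

A *state* is a pair $s=(z,m)$ such that
$$V(s)>0\qquad\text{and}\qquad m-U(z)\le MV(s).$$
We call $m$ its *level*. Levels are negative, because $V(s)>0$ and $U<0$.

For a state $s=(z,m)$, the solution $m+e^{A(r+1)}V(s)-U$ is nonnegative on $\mathsf B(z,r+1)$. By (F1),
$$m-U\le H_r\big(M+e^{A(r+1)}\big)V(s)\quad\text{on }\mathsf B(z,r).\tag{3}$$
Also $U-m\le e^{Ar}V(s)$ on this ball. Therefore
$$|U-m|\le C_rV(s)\quad\text{on }\mathsf B(z,r).\tag{4}$$

**Lemma 6.** *Let $R=R_0+1$. For every state $s=(z,m)$ there is a state $s'=(z',m')$ with*
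$$\rho(z,z')\le R,\qquad\frac{V(s')}{t(z')^\beta}\ge2\,\frac{V(s)}{t(z)^\beta},\qquad m'\ge m+e^{-R}V(s).\tag{5}$$

*Proof.* We first find $z'\in\mathsf B(z,R)$ such that $V^*=V(z',m)$ satisfies
$$\frac{V^*}{t(z')^\beta}\ge4\,\frac{V(s)}{t(z)^\beta},\qquad m-U(z')\le\frac M6V^*.\tag{6}$$
Let $y$ attain the supremum defining $V(s)$.

Suppose $\rho(z,y)\ge1$. Let $z'$ be the point at distance $1$ from $z$ on the geodesic to $y$. Testing the supremum with $y$ gives $V^*\ge e^AV(s)=12H_1V(s)$. The first inequality in (6) follows because $t(z')\le e\,t(z)$. The second follows from (3) with $r=1$, which gives $m-U(z')\le2H_1MV(s)$.

Suppose $\rho(z,y)<1$. Then $U(y)-m\ge V(s)$ and $t(y)\le e\,t(z)$. Let $z'$ be the point $y'$ of Lemma 5. Since $V^*\ge U(z')-m>0$ and $12/e>4$, both inequalities in (6) hold.

Now put $m'=m+V^*/2$. By (2), $V(s')\ge V^*/2$, which gives the second inequality in (5). The third holds because $V^*\ge4e^{-R}V(s)$ by (6). Finally,
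$$m'-U(z')\le\Big(\frac M6+\frac12\Big)V^*\le\Big(\frac M3+1\Big)V(s')\le MV(s'),$$
so $s'$ is a state. ∎

Fix one such successor $Ts=s'$ for each state $s$. Consider an orbit $s_k=T^ks=(z_k,m_k)$, with $z_k=(x_k,t_k)$. The levels increase, so (1) and (2) give $V(s_l)\le e^{A\rho(z_k,z_l)}V(s_k)$ for $k\le l$. Together with (5), this yields
$$2^{\,l-k}\le\frac{V(s_l)}{V(s_k)}\Big(\frac{t_k}{t_l}\Big)^\beta\le e^{(A+1)\rho(z_k,z_l)}.$$
With $c_0=(\log2)/(A+1)$, we obtain the key estimate
$$c_0(l-k)\le\rho(z_k,z_l)\le R(l-k).\tag{7}$$
By (F5), every orbit lies within Hausdorff distance $R_1$ of a geodesic ray from its initial point.

Since the levels are negative, (5) also gives $\sum_kV(s_k)<\infty$. With (4), this already produces one nontangential limit, possibly at $\infty$. It remains to control where the orbit ends and to make it branch.

### 3.3. Orbits that descend

**Lemma 7.** *There are constants $C_0,C_1\ge1$ with the following property. Let $z\in\mathbb H$, and let $v>0$ satisfy $v\ge V(z,U(z))$. Then*
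$$s(z,v):=(z,\ U(z)-C_0v)$$
*is a state, and there is $\xi\in\mathbb R^{n-1}$ such that its orbit satisfies*
$$|x_k-\xi|\le C_1t_k,\qquad t_l\le C_1e^{-c_0(l-k)}t_k\qquad(0\le k\le l).\tag{8}$$

*Proof.* Choose an integer $k_0$ with $2^{(1-k_0)/\beta}<e^{-R_1}$, and put $C_0=e^{Ak_0R}$. Let $s_0=s(z,v)$. Then $V(s_0)\ge C_0v$ and the level is below $U(z)$, so $s_0$ is a state. By (1) and (2),
$$V(s_{k_0})\le V(z_{k_0},m_0)\le C_0v+V(z_{k_0},U(z))\le2C_0v\le2V(s_0).$$
Hence (5) gives $t_{k_0}^\beta\le2^{1-k_0}t(z)^\beta$, and so $t_{k_0}<e^{-R_1}t(z)$.

The geodesic ray associated with the orbit therefore contains a point $w$ with $t(w)<t(z)$ and $\rho(z,w)\le k_0R+R_1$. Geodesics are vertical lines or semicircles. So beyond $w$ the ray descends to a finite point $\xi$ and stays in the cone $\{|x-\xi|\le t\}$. The whole orbit thus lies within a uniformly bounded hyperbolic distance of the segment $\{(\xi,t):0<t\le t(z)\}$.

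This gives the first inequality in (8) and shows that the heights $t_l$ are bounded above. With (7), it also gives
$$|\log(t_k/t_l)|\ge c_0(l-k)-C.$$
Fix $k$. The sequence $l\mapsto\log(t_k/t_l)$ is bounded below, so it tends to $+\infty$. Its steps have size at most $R$, so it cannot change sign once $c_0(l-k)-C>R$. It is therefore positive in that range, which proves the second inequality in (8) there. For the remaining $l$, the difference $l-k$ is bounded, and it suffices to enlarge $C_1$. ∎

Call a state *descending* if it lies on the orbit of some state $s(z,v)$ from Lemma 7.

### 3.4. Random branching

Put $C_2=2C_1+1$, and fix an integer $k_1\ge1$ with $C_1e^{-c_0k_1}\le1/(8C_2)$. We give each descending state $s=((x,t),m)$ two descending children.

The first child is $s^0=T^{k_1}s=((x',t'),m')$. By (5) and (8),
$$e^{-k_1R}t\le t'\le\frac t{8C_2},\qquad|x'-x|\le2C_1t,\qquad m'\ge m+e^{-R}V(s).\tag{9}$$

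For the second child, put $z^*=(x'+te_1,t')$. Its hyperbolic distance from $(x,t)$ is bounded by a constant. By (1), (2) and (4),
$$V(z^*,U(z^*))\le V(z^*,m)+|U(z^*)-m|\le C_3V(s).$$
Define $s^1=s(z^*,C_3V(s))$. By (4), its level is at least $m-C_4V(s)$.

Choose $q\in(0,\frac12)$ so small that
$$c_1:=(1-q)e^{-R}-qC_4>0.$$
Start at the state $\sigma_0=s(z_0,u(z_0))$, where $z_0$ is the point in Theorem 3. This is allowed because $U<0$ implies $V(z_0,U(z_0))\le u(z_0)$. At each step, independently, pass to the first child with probability $1-q$ and to the second with probability $q$. From now on, write $\sigma_k=((x_k,t_k),m_k)$ for the resulting random states.

By the choice of $q$,
$$\mathbb E(m_{k+1}-m_k)\ge c_1\,\mathbb EV(\sigma_k).$$
Since $m_k<0$ and $m_0=-(1+C_0)u(z_0)$, summation gives
$$\mathbb E\sum_{k\ge0}V(\sigma_k)\le Cu(z_0).\tag{10}$$

For either child, $|x_{k+1}-x_k|\le C_2t_k$ and $t_{k+1}\le t_k/(8C_2)$. Thus $\xi=\lim x_k$ exists, and
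$$|\xi-x_k|\le2C_2t_k.\tag{11}$$
Let $\mu$ be the law of $\xi$. It has the required support by (11).

*The variation estimate.* By (9) and (11), every point $(\xi,t)$ with $t_{k+1}<t\le t_k$ is at bounded hyperbolic distance from $(x_k,t_k)$. At most $k_1R+1$ of the heights $e^{-j}t_0$ lie in this interval. So (4) gives
$$\operatorname{Var}_{r,t_0}u(\xi)\le C_r\sum_kV(\sigma_k),$$
and (10) gives the claimed integral bound.

*The estimate for $\mu$.* Suppose two sequences of choices agree for exactly $k$ steps. Their next points have the same height $t_{k+1}$ and are at horizontal distance $t_k$. By (9) and (11), their limits are at distance at least
$$t_k-4C_2t_{k+1}\ge\tfrac12t_k\ge\tfrac12e^{-kk_1R}t_0.$$
Consequently, if $\operatorname{diam}E<\frac12e^{-kk_1R}t_0$, then all sequences with limit in $E$ share their first $k+1$ choices. Hence $\mu(E)\le(1-q)^{k+1}$. This is the required estimate, with
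$$\alpha=\frac{-\log(1-q)}{k_1R}.$$
Theorem 3 is proved. ∎

## 4. Proof of Theorem 1

A sense-preserving Möbius map between $\mathbb B^n$ and $\mathbb H$ preserves $K$-quasiregularity, nontangential approach and Hausdorff dimension. So we may work in $\mathbb H$. After a rigid motion of the target, we may assume $f_1>0$.

Hadamard's inequality gives $|Df|^n\le KJ_f\le K|\nabla f_1|\,|Df|^{n-1}$. Hence $|\nabla f_i|\le K|\nabla f_1|$ almost everywhere, for each $i$. By (F3) and (F4),
$$\operatorname*{osc}_{\mathsf B(z,r)}f_i\le C_rK\|\nabla f_1\|_{L^n(\mathsf B(z,r+1))}\le C_r'K\operatorname*{osc}_{\mathsf B(z,r+2)}f_1.$$
Therefore $\operatorname{Var}_{r,t_0}f\le C_r\operatorname{Var}_{r+2,t_0}f_1$.

Apply Theorem 3 to $f_1$, with $z_0$ chosen so that $\mu$ is supported in the given open set. For $\mu$-almost every $\xi$, we have $\operatorname{Var}_{r,t_0}f(\xi)<\infty$ for all integers $r\ge1$. At these points $f$ has a finite nontangential limit. By the mass distribution principle, they form a set of positive $\alpha$-dimensional Hausdorff measure. ∎

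## 5. Proof of Theorem 2

From now on $d=n-1$, and $c,C$ denote positive constants depending only on $n$. Statements about derivatives hold almost everywhere. Put
$$\tau(y)=\operatorname{dist}(y,2\mathbb Z)\quad(y\in\mathbb R),\qquad \ell(v)=v_1+\dots+v_d\quad(v\in\mathbb R^n),$$
and define the folding map $P:\mathbb R^d\to\mathbb R^n$ by
$$P(y)=(\tau(y_1),\dots,\tau(y_d),0).$$
Thus $\ell(P(y))$ is the $\ell^1$-distance from $y$ to $2\mathbb Z^d$.

### 5.1. Passing from one frequency to the next

The following map deforms the coarse folding $NP(y/N)$ into a large multiple of the fine folding $P(y)$. Its Jacobian is positive, and $\ell$ decreases very little during the deformation.

**Lemma 8.** *Let $N\ge9$ be an odd integer and put $s_0=\log N$. There is a locally Lipschitz map $\Psi:\mathbb R^d\times[0,\infty)\to\mathbb R^n$ with $\Psi(y,0)=NP(y/N)$ such that, with $W(y,s)=\Psi(y,s)-\Psi(y,0)$, the following hold.*

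**(a)** $|D_y\Psi|\le C(1+s)$, $\ |\partial_s\Psi|\le C$, *and* $\det(D_y\Psi,\partial_s\Psi)\ge c(1+s)^{d-1}$.

**(b)** *For $s\le N^3$,*
$$\ell(W)\ge s\,\ell(P(y))-C\log^2N,\qquad|W-s\,\partial_sW|\le C\log^2N.$$

**(c)** *For $s\ge s_0$, the remainder $Y=W-sP(y)$ satisfies*
$$|Y|\le Cs,\qquad|\partial_sY|\le C,\qquad|D_yY|\le Cs\,s_0^{-1/4}.$$

*Proof.* **Step 1: a family of zigzags on the line.** Put $\tau_N(y)=N\tau(y/N)$ and
$$b(s)=\frac12\int_0^s\min(1,s_0/r)\,dr.$$
We define nodes $p_j(s)$ and values $v_j(s)$ for $j\in\mathbb Z$. We then let $\phi(\cdot,s)$ be the piecewise linear function with these nodes and with $\phi(p_j(s),s)=v_j(s)$.

For $s\ge2$, set $p_j(s)=j$ and $v_j(s)=\tau_N(j)+s\tau(j)-b(s)$. Then
$$\phi(y,s)=\tau_N(y)+s\tau(y)-b(s)\qquad(s\ge2).\tag{12}$$

Call $[j,j+1]$ *reversed* if $\tau_N'=-\tau'$ on it. Since $N$ is odd, the reversed intervals in each $[iN,(i+1)N]$ are the 2nd, 4th, …, $(N-1)$st unit intervals. So each integer $j\notin N\mathbb Z$ is an endpoint of exactly one reversed interval. Let $p_j(0)$ be the midpoint of that interval. For $j\in N\mathbb Z$, let $p_j(0)=j$.

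Put $v_j(0)=\tau_N(p_j(0))$, and let $p_j$ and $v_j$ be affine in $s$ on $[0,2]$. The nodes are strictly increasing in $j$ for $s>0$, and $\phi(\cdot,0)=\tau_N$.

For $0<s\le2$, the slope of $\phi$ on $(p_j,p_{j+1})$ is $(-1)^j$ if $[j,j+1]$ is reversed. Otherwise it lies between its initial value $(-1)^j$ and its final value $3(-1)^j$. For $s\ge2$ it is $(-1)^j(s\pm1)$. In all cases,
$$\tfrac13(1+s)\le(-1)^j\phi_y\le3(1+s)\quad\text{on }(p_j,p_{j+1}).\tag{13}$$
The derivatives $p_j'$ and $v_j'$ are bounded, and $p_j'=0$ for $s>2$. Hence $|\phi_s|\le C$.

The even nodes are minima and the odd nodes are maxima. Since $b(2)=1$, we have $v_j(2)=\tau_N(j)-(-1)^j$. Also $v_j(0)=\tau_N(j)-\frac12(-1)^j$ for $j\notin N\mathbb Z$, and $v_j(0)=\tau_N(j)$ for $j\in N\mathbb Z$. Thus the minima move down and the maxima move up:
$$(-1)^{j+1}v_j'(s)\ge\begin{cases}1/4,&0<s<2,\\ b'(s),&s>2.\end{cases}\tag{14}$$

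**Step 2: the last coordinate.** For $p_j(s)\le y\le p_{j+1}(s)$, put
$$\delta(y,s)=\min\{|\phi(y,s)-v_j(s)|,\ |\phi(y,s)-v_{j+1}(s)|\}.$$
For $y\in\mathbb R^d$, put
$$\Delta(y,s)=\min\{s,\delta(y_1,s),\dots,\delta(y_d,s)\},\qquad\sigma(y,s)=\prod_{i=1}^d\operatorname{sgn}\phi_y(y_i,s).$$
Let $\kappa(s)$ equal $1$ on $[0,2]$, $(2/s)^{1/4}$ on $[2,s_0]$, and $(2/s_0)^{1/4}$ on $[s_0,\infty)$. Define
$$h=\sigma\kappa\Delta,\qquad\Psi(y,s)=\big(\phi(y_1,s),\dots,\phi(y_d,s),h(y,s)\big).$$
The function $\Delta$ vanishes at $s=0$ and wherever $\sigma$ changes sign. So $\Psi$ is locally Lipschitz and $\Psi(y,0)=NP(y/N)$. The upper bounds in (a) follow from Step 1 and from $|\kappa'|\Delta\le\frac14$. In particular, $|W|\le Cs$.

**Step 3: the Jacobian.** The vector field
$$X=\partial_s-\sum_{i=1}^d\frac{\phi_s(y_i,s)}{\phi_y(y_i,s)}\,\partial_{y_i}$$
annihilates the first $d$ coordinates of $\Psi$. A column operation therefore gives
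$$\det(D_y\Psi,\partial_s\Psi)=(\kappa'\Delta+\kappa\,X\Delta)\prod_{i=1}^d|\phi_y(y_i,s)|.$$

Almost everywhere, the derivative of a minimum equals the derivative of a function attaining it. So $X\Delta$ equals either $1$ or $(-1)^{j+1}v_j'$ for some $j$. By (14) and $\Delta\le s$,
$$\kappa'\Delta+\kappa X\Delta\ge\begin{cases}1/4,&0<s<2,\\ -\kappa/4+\kappa/2\ge1/(2s),&2<s<s_0,\\ \kappa s_0/(2s)\ge1/s,&s>s_0.\end{cases}$$
With (13), this proves (a).

**Step 4: the remaining estimates.** For $s\le s_0$, part (b) follows from $|W|\le Cs$ and $|\partial_sW|\le C$.

For $s\ge s_0$, formula (12) gives $Y=(-b,\dots,-b,h)$. In this range $\kappa$ is constant and
$$h=\sigma\kappa\min_i\,(s\pm1)\operatorname{dist}(y_i,\mathbb Z),$$
where the $i$th sign depends only on the unit interval containing $y_i$. This gives (c), and also $|h-s\,\partial_sh|\le1$. Finally, $0\le sb'(s)\le b(s)\le C\log^2N$ for $s\le N^3$, which proves (b). ∎

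By (a) and the multilinearity of the determinant, we can fix $\eta=\eta(n)\in(0,\frac12]$, independent of $N$, such that
$$\det(D_y\Psi+\mathcal E,\ \partial_s\Psi)\ge c(1+s)^{d-1}\quad\text{for every }n\times d\text{ matrix }\mathcal E\text{ with }|\mathcal E|\le2\eta.\tag{15}$$
Indeed, adding $\mathcal E$ changes the determinant by at most $C\eta(1+s)^{d-1}$.

To start the construction we need a version of the Zorich map.

**Lemma 9.** *Put $\mathbf 1=(1,\dots,1,0)$ and*
$$h_0(x)=\Big(\prod_{i=1}^d\tau'(x_i)\Big)\min_i\operatorname{dist}(x_i,\mathbb Z),\qquad\Theta=P-\tfrac12\mathbf 1+\eta h_0e_n.$$
*Then $\Theta$ is Lipschitz, and*
$$c\le|\Theta|\le C,\qquad |D\Theta-DP|\le\eta,\qquad \det(D\Theta,\Theta)=\eta/2.$$

*Proof.* The function $h_0$ is $1$-Lipschitz, and $|h_0|=\frac12-\max_{i\le d}|\Theta_i|$. This gives everything except the determinant. If the index $i$ attains the maximum, the column operation of Step 3 gives $\det(D\Theta,\Theta)=\eta(|h_0|+|\Theta_i|)=\eta/2$. ∎

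### 5.2. A map that tends to infinity outside a small set

**Proposition 10.** *For every $\varepsilon>0$ there are a quasiregular map $F:\mathbb H\to\{\ell>0\}$ and a set $E\subset\mathbb R^d$ with $\dim E\le\varepsilon$, such that $\ell\circ F\to+\infty$ nontangentially at every point of $\mathbb R^d\setminus E$.*

*Proof.* Fix $\gamma\in(0,\frac12)$ with $4\gamma d\le\varepsilon$. The odd integer $N$ will be large in terms of $n$ and $\gamma$. Put $L=N^{1-\gamma}$ and
$$w(x)=\tfrac12+L\,\ell(P(x)),\qquad a_k(x)=\prod_{j=0}^{k-1}w(N^jx),\qquad S_k(x)=Nw(N^kx),$$
with $a_0=1$. For large $N$,
$$s_0< N/2\le S_k\le N^3,\qquad a_kS_k=Na_{k+1},\qquad a_k\le2a_{k+1},\tag{16}$$
$$|\nabla\log a_k|\le CLN^{k-1},\qquad|\nabla\log S_k|\le CLN^k.\tag{17}$$

Let $o=\frac12\mathbf 1+e_1$ and $g_0=o+\Theta$. Define recursively
$$G_k(x,s)=g_k(x)+\frac{a_k(x)}N\,W(N^{k+1}x,s)\quad(0\le s\le S_k(x)),\qquad g_{k+1}(x)=G_k(x,S_k(x)).$$
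These maps are locally Lipschitz, and $G_k(x,0)=g_k(x)$.

**Step 1: a lower bound for $\ell$.** We claim that
$$\ell(g_k)\ge\frac{a_{k+1}}L,\qquad\ell(G_k)\ge\frac{a_{k+1}}{2L}.\tag{18}$$
The first inequality holds for $k=0$, since $\ell(g_0)=1+\ell(P)$. Suppose it holds for $k$. For large $N$, the error term from Lemma 8(b) satisfies
$$\frac{Ca_k\log^2N}{N}\le\frac{2C\log^2N}{N^\gamma}\cdot\frac{a_{k+1}}L\le\frac{a_{k+1}}{2L}.$$
Hence
$$\ell(G_k(x,s))\ge\frac{a_{k+1}}{2L}+\frac{a_ks}N\,\ell(P(N^{k+1}x)).$$
This gives the second inequality in (18). At $s=S_k$, the right side equals $a_{k+2}/L$, which completes the induction.

**Step 2: the highest frequency dominates.** We claim that
$$|Dg_k(x)-a_kN^kDP(N^kx)|\le\eta\,a_kN^k.\tag{19}$$
For $k=0$ this is Lemma 9. Suppose it holds for $k$. We have
$$g_{k+1}=g_k+a_{k+1}P(N^{k+1}x)+\frac{a_k}N\,Y(N^{k+1}x,S_k).$$
Lemma 8(c) bounds the local Lipschitz constants of $Y$ in $y$ and in $s$. It follows that $|Dg_{k+1}-a_{k+1}N^{k+1}DP(N^{k+1}x)|$ is at most
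$$C\Big(a_kN^k+|\nabla a_{k+1}|+\frac{S_k|\nabla a_k|}N+a_kN^kS_k\,s_0^{-1/4}+\frac{a_k|\nabla S_k|}N\Big).$$
Divide by $a_{k+1}N^{k+1}=a_kN^kS_k$. By (16) and (17), the quotient is at most
$$C\big(N^{-\gamma}+(\log N)^{-1/4}\big).$$
This is less than $\eta$ for large $N$, uniformly in $k$. So (19) holds for $k+1$.

**Step 3: the Jacobian of $G_k$.** Put $y=N^{k+1}x$ and $\zeta=N^{-k-1}\nabla\log a_k$, so that $|\zeta|\le C/N$. Note that $DP(N^kx)=D_y\Psi(y,0)$ and $\partial_sW=\partial_s\Psi$. Differentiating gives
$$D_xG_k=a_kN^k\big(D_y\Psi+\mathcal E+s\,\partial_s\Psi\otimes\zeta\big),\qquad\partial_sG_k=\frac{a_k}N\,\partial_s\Psi,\tag{20}$$
where
$$\mathcal E=\Big(\frac{Dg_k}{a_kN^k}-DP(N^kx)\Big)+(W-s\,\partial_sW)\otimes\zeta.$$
By (19) and Lemma 8(b), $|\mathcal E|\le\eta+CN^{-1}\log^2N\le2\eta$ for large $N$. The columns of $s\,\partial_s\Psi\otimes\zeta$ are multiples of $\partial_sG_k$, so they do not affect the determinant. By (15),
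$$\det(D_xG_k,\partial_sG_k)\ge c\,(a_kN^k)^d\,\frac{a_k}N.\tag{21}$$

**Step 4: assembling the map.** Let $\chi_k$ be the affine function with $\chi_k(N^{-k})=0$ and $\chi_k(N^{-k-1})=1$. Then $N^k\le-\chi_k'\le2N^k$. Define
$$\widetilde F(x,t)=\begin{cases}o+e^{1-t}\Theta(x),&t\ge1,\\ G_k\big(x,\chi_k(t)S_k(x)\big),&N^{-k-1}\le t\le N^{-k},\quad k\ge0.\end{cases}$$
The definitions agree at $t=N^{-k}$, where both equal $g_k$. So $\widetilde F$ is locally Lipschitz in $\mathbb H$.

For $t>1$, Lemma 9 gives $|D\widetilde F|\le Ce^{1-t}$ and $-J_{\widetilde F}=\frac\eta2e^{n(1-t)}$.

In the $k$th layer, the change of variables $(x,t)\mapsto(x,\chi_k(t)S_k(x))$ is locally bi-Lipschitz, with Jacobian $\chi_k'S_k\le-N^{k+1}/2$. By (16), (17), (20) and (21),
$$|D\widetilde F|\le C(n,N)\,a_kN^k,\qquad-J_{\widetilde F}\ge c\,(a_kN^k)^n.$$
The constants do not depend on $k$.

Let $F$ be $\widetilde F$ with the sign of its last coordinate changed. Then $F$ is quasiregular and $\ell\circ F=\ell\circ\widetilde F$. This function is positive for $t\le1$ by (18), and it is at least $1$ for $t\ge1$.

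**Step 5: the exceptional set.** Call an index $j$ *bad* for $x$ if $\ell(P(N^jx))\le N^{2\gamma-1}$. If $j$ is not bad, then $w(N^jx)\ge N^\gamma$. Let $E_k$ be the set of $x$ for which more than $(1-\gamma)k$ of the indices $0,\dots,k-1$ are bad. For large $N$,
$$a_k(x)\ge2^{-k}N^{\gamma^2k}\ge2^k\qquad(x\notin E_k).\tag{22}$$

On a cube of the grid $N^{-j}\mathbb Z^d$, the function $\ell(P(N^jx))$ is $N^j$ times the $\ell^1$-distance to one of the vertices. The points of this cube for which $j$ is bad are therefore covered by at most $(2N^{2\gamma})^d$ of its $N^d$ subcubes of side $N^{-j-1}$.

There are at most $2^k$ possible sets of bad indices. For a point of $E_k$, fewer than $\gamma k$ indices are not bad. So, for large $N$, the part of $E_k$ in a unit grid cube is covered by at most
$$2^k(2N^{2\gamma})^{dk}N^{\gamma dk}\le N^{4\gamma dk}$$
cubes of side $N^{-k}$. Hence $E=\limsup_kE_k$ satisfies $\dim E\le4\gamma d\le\varepsilon$.

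If $\xi\notin E$, then (18) and (22) give $\ell(F(\xi,t))\to\infty$ as $t\to0$. After a rotation of the target, $\ell\circ F$ is a multiple of a coordinate function, so it is a positive solution by (F4). Harnack's inequality now shows that the convergence is nontangential. ∎

### 5.3. Completion of the proof

Let $\Pi=\{\ell>0\}$. Compose $F$ with a sense-preserving Möbius map that takes $\Pi$ onto a ball and $\infty$ to $0$. The result is a nonconstant bounded quasiregular map $g$ with nontangential limit $0$ at every point of $\mathbb R^d\setminus E$.

To obtain $f$, let $\psi$ be a diffeomorphism of the closed hemisphere $\overline\Pi\cap S^{n-1}$ onto the closed unit ball of $\mathbb R^d$. For $r>0$ and $v$ in this hemisphere, put
$$\Phi(rv)=\big((2+\psi_1(v))\cos\log r,\ \pm(2+\psi_1(v))\sin\log r,\ \psi_2(v),\dots,\psi_d(v)\big).$$
This is a bounded local diffeomorphism of $\overline\Pi\setminus\{0\}$. Choose the sign so that it preserves orientation. It is invariant under dilation by $e^{2\pi}$, so its distortion is bounded by compactness. Hence $f=\Phi\circ F$ is bounded and quasiregular.

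Along any nontangential path ending at $\xi\notin E$, the continuous function $\log|F|$ tends to $\infty$. So, arbitrarily far along the path, $f_1$ takes both values $\ge1$ and values $\le-1$. Thus $f$ has no limit along the path.

Finally, transfer $f$ and $g$ to $\mathbb B^n$ by a Möbius map, and add the image of $\infty$ to the exceptional set. Radii correspond to geodesic rays, and these are nontangential. Theorem 2 follows. ∎

## 6. Proof of Proposition 4

We again work in $\mathbb H$. Let $r:\mathbb R\to[0,1]$ be the continuous function that vanishes outside $[0,2]$, is affine on $[0,\frac32]$ and on $[\frac32,2]$, and has $r(\frac32)=1$. Put $\lambda=-\log_{12}t$ and
$$Z_k=r(\lambda-k)\,\Theta(12^kx)\quad(k\in\mathbb Z),\qquad f=\Big(\sum_{k\text{ even}}Z_k,\ \sum_{k\text{ odd}}Z_k\Big).$$
At each point, at most one term of each sum is nonzero. So $f$ is bounded and locally Lipschitz, and $|Df|\le C/t$.

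By Lemma 9, the Jacobian of $Z_k$ in the variables $(x,\lambda)$ is
$$\frac\eta2\,12^{kd}\,(r^dr')(\lambda-k).$$
For $k+1<\lambda<k+2$, only $Z_k$ and $Z_{k+1}$ are nonzero, one in each factor. The sum of their Jacobians, divided by $\frac\eta2 12^{kd}$, is at least
$$(2/3)^n\quad\text{if }\lambda<k+\tfrac32,\qquad\qquad\tfrac23\cdot4^d-2\ge\tfrac23\quad\text{if }\lambda>k+\tfrac32.$$
Since $d\lambda/dt=-1/(t\log12)$, this gives $-\star f^*\omega\ge c\,t^{-n}$. After precomposing with $x_1\mapsto-x_1$, we have $|Df|^n\le K\star f^*\omega$.

The first $\mathbb R^n$-component of $f$ vanishes when $\lambda\in2\mathbb Z$, and has norm at least $c$ when $\lambda\in\frac32+2\mathbb Z$. Along every geodesic ray, $\lambda$ tends to $+\infty$ or $-\infty$. So $f$ has no limit along any geodesic ray. Transferring $f$ to the ball completes the proof. ∎
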